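\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{eucal}
\usepackage[hidelinks]{hyperref}

\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\Nilp}{\mathrm{Nilp}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\Shv}{\mathsf{Shv}}
\newcommand{\Vect}{\mathsf{Vect}}
\newcommand{\Disk}{\mathsf{Disk}}
\newcommand{\Hk}{\mathsf{Hk}}
\newcommand{\Four}{\mathsf{Four}}
\newcommand{\K}{\mathsf K}
\newcommand{\triv}{\mathrm{triv}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\pH}{{}^pH}
\newcommand{\cA}{\mathscr A}
\newcommand{\cC}{\mathscr C}
\newcommand{\cD}{\mathscr D}
\newcommand{\cE}{\mathscr E}
\newcommand{\cF}{\mathscr F}
\newcommand{\cH}{\mathscr H}
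\newcommand{\cL}{\mathscr L}
\newcommand{\cO}{\mathscr O}
\newcommand{\cU}{\mathscr U}
\newcommand{\cV}{\mathscr V}
\newcommand{\cY}{\mathscr Y}
\newcommand{\cZ}{\mathscr Z}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\SSu}{SS}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{void}[subsubsection]{}
\numberwithin{equation}{section}

\title{Quantum Betti geometric Langlands for $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective complex curve and suppose that $\zeta\in\C^\times$ is not a root of unity. We prove that the factorization homology of $\Rep_\zeta(\GL_n)$ over $X$ is equivalent to the category of $\zeta$-twisted sheaves on $\Bun_n$ with nilpotent singular support. This is the quantum Betti geometric Langlands conjecture of Ben-Zvi and Nadler for $\GL_n$, in every genus, at the non-torsion levels defined by the determinant line bundle.
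\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

A reductive group $G$, a level $q$, and a smooth projective connected complex curve $X$ give rise to two DG categories. One is the factorization homology $\int_X\Rep_q(\check G)$, which only sees the oriented surface underlying $X$ (\emph{cf.}~\cite{BZBJ}). The other consists of $q$-twisted sheaves on $\Bun_G$ with nilpotent singular support. Ben-Zvi and Nadler conjecture that the two are equivalent (\emph{cf.}~\cite[Conjecture 4.27]{BZN}).

Chen and Zhao prove this for tori, using nonabelian Poincar\'e duality \cite{CZ}. For nonabelian groups, the untwisted case holds after renormalizing the spectral side, by the work of Gaitsgory, Raskin, and their collaborators \cite{GR}. That proof starts from the Hecke action. Park constructs the corresponding spectral action in the metaplectic setting \cite{Park}, but at non-torsion levels the Hecke action carries no information. Bogdanova instead uses Whittaker coefficients to construct a functor, which is expected to be the equivalence \cite{Bog2}. The de Rham quantum equivalence at irrational level is the subject of the recent preprint \cite{OAI}. It compares two categories of twisted D-modules, and we do not use it.

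We know of no nonabelian group for which the Betti conjecture has been established at a non-torsion level. In this note we establish it for $\GL_n$. Write $\Bun_n$ for the stack of rank $n$ vector bundles $M$ on $X$, and $\cL$ for the line bundle $\det R\Gamma(X,\End M)$.

\begin{thm*}
Let $n\ge 2$ and suppose that $\zeta\in\C^\times$ is not a root of unity. For $X$ of any genus, there is an equivalence of DG categories
$$
\int_X\Rep_\zeta(\GL_n)\simeq\Shv_{\Nilp,\zeta}(\Bun_n),
$$
where the sheaves on the right are twisted by $\cL$ with monodromy $\zeta$.
\end{thm*}

In particular, the right-hand side depends on $X$ only through its genus. (For untwisted sheaves, see \cite{FK}.)

The theorem falls short of the full conjecture. We do not treat other groups, roots of unity, or the additional levels pulled back along $\det:\GL_n\to\mathbb G_m$. Nor have we compared our functor with that of \cite{Bog2}.

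\subsection*{Contents of this note}

We follow the chain of Fourier transforms by which Drinfeld and Laumon construct automorphic sheaves \cite{Dri,Lau1,FGV}. Its use at a quantum level goes back to the work surveyed by Stoyanovsky \cite{Sto}. The chain links $\Bun_n$ to the stack $\cY_1$ of rank one coherent sheaves with a generically nonzero section.

In \S\ref{sec-local}, we identify a category of twisted sheaves on $\cY_1$ with the factorization homology of the \emph{polynomial} representations of the quantum group (\emph{cf.}~Corollary \ref{cor-local}). This is a Betti form of the relation between mirabolic D-modules and Cherednik algebras, due to Gan--Ginzburg and Finkelberg--Ginzburg \cite{GG,FG}.

In \S\ref{sec-global}, we show that the chain becomes an equivalence as the degree tends to infinity (\emph{cf.}~Theorem \ref{thm-main}). Full faithfulness is a codimension estimate; for a related result on untwisted D-modules, see \cite{Ber}. Essential surjectivity rests on the fact that nilpotence of the singular support of a twisted sheaf can be tested on generically regular Higgs fields (\emph{cf.}~Corollary \ref{cor-regular}). The link between regular Higgs fields and Whittaker coefficients is taken from F{\ae}rgeman--Raskin and Bogdanova \cite{FR,Bog1}. The contraction charts which we use are modeled on those of Drinfeld--Gaitsgory \cite{DG}.

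\section{Preparation}

In this section, we collect facts about twisted sheaves, the Fourier transform, and factorization homology. Throughout, $X$ has genus $g$ and canonical bundle $\omega$. We fix a point $x\in X$, an integer $n\ge2$, and $\zeta\in\C^\times$ which is not a root of unity.

\subsection{Twisted sheaves}

\begin{void}
Stacks are algebraic and locally of finite type over $\C$. We consider all complexes of sheaves of $\C$-vector spaces in the analytic topology, with no finiteness condition on stalks.

A line bundle $\cL$ on a stack $Y$ determines the DG category $\Shv_\zeta(Y)$ of \emph{twisted sheaves}. A local generator $\sigma$ of $\cL$ turns a twisted sheaf $G$ into an ordinary sheaf $G_\sigma$, and $G_{f\sigma}=G_\sigma\otimes\K(f)$. Here $\K(f)$ is the pullback along $f$ of the rank one local system on $\C^\times$ with monodromy $\zeta$.

A point of $Y$ is \emph{irrelevant} if its stabilizer contains a copy of $\mathbb G_m$ acting nontrivially on $\cL$. Twisted sheaves have zero stalks at such points. Hence, if the complement of an open embedding $j$ consists of irrelevant points, then $j^*$ is an equivalence and $j_!=j_*$.
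\end{void}

\begin{void}
We use the following facts from \cite[\S8.5, \S10.3]{KS}. A sheaf whose singular support $\SSu$ lies in a closed conic algebraic Lagrangian is weakly constructible. Such sheaves carry the perverse $t$-structure, for which vanishing cycles are exact. The singular support of a complex is the union of those of its perverse cohomologies, and it can only shrink on passing to a perverse subquotient.

Our perverse sheaves may have stalks of infinite dimension. For a fixed Lagrangian on a quasi-compact stack, the $t$-structure is left and right complete. The functors to which we apply singular support estimates preserve colimits and have finite amplitude, so it suffices to check these estimates on perverse sheaves.
\end{void}

\begin{void}
\label{void-approx}
Let $f:Y\to B$ be a map of complex manifolds of relative dimension $e$, written in local coordinates. We say that covectors $\phi_j\in T^*_{b_j}B$ \emph{approximate} $\xi\in T^*_yY$ if there are points $y_j\to y$ such that
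$$
b_j\to f(y),\qquad {}^tf'(y_j)\phi_j\to\xi,\qquad |b_j-f(y_j)|\,|\phi_j|\to0.
$$
Let $F$ be a bounded complex on $B$. Every covector in $\SSu(f^*F)$ is approximated by a sequence in $\SSu(F)$. If all sequences in $\SSu(F)$ approximating points of an open set $\Omega\subset T^*Y$ are bounded, then the cone of $f^*F[2e]\to f^!F$ has no singular support in $\Omega$ (\emph{cf.}~\cite[\S6.2, Corollary 6.4.4, \S6.7]{KS}).
\end{void}

\begin{void}
A sheaf on a vector bundle is \emph{monodromic} if it is locally constant along the orbits of $\mathbb G_m$. Such sheaves carry a monodromy automorphism, which commutes with morphisms of all degrees.
\end{void}

\begin{lem}
\label{lem-conic}
Let $Y\to Y_0$ be a vector bundle over a manifold, and let $G$ be a bounded monodromic sheaf on $Y$ which vanishes on the zero section. Let $\xi\in\SSu(G)$ lie over a point $y_0$ of the zero section, and let $\eta\in T^*_{y_0}Y_0$ be its restriction. Then the pullback of $\eta$ belongs to $\SSu(G)$ at some \emph{nonzero} point of the fiber over $y_0$.
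\end{lem}

\begin{proof}
Let $b$ be the blow-up of the zero section, so $G=b_*b^*G$. Locally, the blow-up is $Z\times\C$, with $Z$ open in the projectivization of $Y$. The sheaf $b^*G$ vanishes on $Z\times0$ and is locally constant along $\C^\times$. Hence it is the cone of an endomorphism of $G_1\boxtimes W$, where $G_1$ is its restriction to $Z\times1$ and $W$ is the extension by zero of the universal local system on $\C^\times$. Thus $\SSu(b^*G)\subset\SSu(G_1)\times T^*\C$.

Since $b$ is proper, the pullback of $\xi$ lies in $\SSu(b^*G)$ at some point of $Z\times0$. Its component along $Z$ is the pullback of $\eta$, which therefore lies in $\SSu(G_1)$. Finally, over $Z\times\C^\times$, the singular support of $G$ is the pullback of $\SSu(G_1)$.
\end{proof}

\subsection{The Fourier transform}

\begin{void}
\label{void-fourier}
Let $E$ be a perfect complex of amplitude $[-1,1]$ on a stack. We use the same letter for its total space. The Fourier--Sato transform $\Four$, from monodromic sheaves on $E$ to those on $E^\vee$, is defined by the kernel $\C_{\{\mathrm{Re}\langle\cdot,\cdot\rangle\le0\}}[\rk E]$.

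Locally on the base, write $E=[E^{-1}\to E^0\to E^1]$. Sheaves on $E$ are then sheaves on $E^0$ which are supported on the kernel of the differential and invariant under $E^{-1}$. The usual transform for $E^0$ exchanges these two conditions. Thus the following properties pass from vector bundles to $E$ (\emph{cf.}~\cite[\S3.7, Theorem 5.5.5, \S10.3]{KS}). They also hold for twistings pulled back from the base.
\begin{enumerate}
\item $\Four$ is a $t$-exact equivalence, whose inverse is again a Fourier transform.
\item It commutes with external products, and with $*$-pullback, $!$-pullback, and $!$-pushforward along maps of bases.
\item For a linear map $a$, it takes $a_!$ and $a^*$ to $({}^ta)^*$ and $({}^ta)_!$, up to shifts.
\item It preserves singular support, under the Legendre identification of the two cotangent bundles.
\item On a line, it takes the extension by zero of a nontrivial rank one local system on $\C^\times$ to that of the inverse local system.
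\end{enumerate}
\end{void}

\subsection{The quantum group}

\begin{void}
Put $q=\zeta^n$. Consider $\Z$-graded integrable $U_q(\mathfrak{sl}_n)$-modules of type $1$, whose part of degree $m$ has weights in the class $m\in\Z/n$ modulo the root lattice. We use the usual braiding and ribbon twist, with $q^{1/n}=\zeta$. This category is semisimple, with simple objects indexed by the dominant weights $\lambda$ of $\GL_n$. Its derived category is $\Rep_\zeta(\GL_n)$. The quadratic form of this level is $\zeta^{\sum_{i<j}(\lambda_i-\lambda_j)^2}$, the one attached to $\det R\Gamma(X,\End M)$.

The ribbon structure makes $\Rep_\zeta(\GL_n)$ an $\mathbb E_X$-algebra in DG categories (\emph{cf.}~\cite{SW}, \cite[\S2.3--2.4]{CZ}). Let $\St$ be the standard representation, in degree $1$. Its twist is $\zeta^{n^2-1}$, and the braiding $\sigma$ on $\St\otimes\St$ satisfies
\begin{equation}
\label{eq-hecke}
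(\sigma-\zeta^{n-1})(\sigma+\zeta^{-n-1})=0.
\end{equation}
We call $\sigma\mapsto-\zeta^{-n-1}$ the \emph{sign character} of a braid group.

The object $\det$, the trivial module in degree $n$, is the sign-isotypic part of $\St^{\otimes n}$. It has trivial twist and braids trivially with all objects. Let $\cA=\bigoplus_{d\ge0}\cA_d$ be the subcategory generated by the summands of the objects $\St^{\otimes d}$.
\end{void}

\begin{void}
\label{void-hecke}
For $U\subset X$ open, let $\Conf_d(U)$ be the space of unordered configurations of $d$ points. We twist by the line bundle $\bigotimes_i(T_{x_i}X)^{n^2-1}$. On a disk, a coordinate turns a twisted local system into a representation of the braid group.

Let $\Hk_d(U)$ be the abelian category of twisted local systems for which half twists satisfy \eqref{eq-hecke}, and for which the sign character does not occur on any $n+1$ points lying in a disk.

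Let $\Disk(X)$ be the poset of finite disjoint unions of open disks in $X$. For $U\in\Disk(X)$, quantum Schur--Weyl duality \cite{Jim} gives an equivalence
$$
\cA_d(U)^\heartsuit\simeq\Hk_d(U),\qquad Y\mapsto\Hom(\St_{x_1}\otimes\cdots\otimes\St_{x_d},Y).
$$
We choose conventions so that a positive half twist acts through $\sigma$; the opposite convention replaces $\zeta$ by $\zeta^{-1}$. The right adjoints of the structural functors of $\cA$ correspond to restriction of local systems.

Factorization homology is the colimit over $\Disk(X)$ (\emph{cf.}~\cite[\S5.5.2]{Lur}). Passing to right adjoints, we find that the degree $d$ part of $\int_X\cA$ is
$$
\cC_d:=\lim_{U\in\Disk(X)}D(\Hk_d(U)).
$$
Let $\tau:\cC_{d+n}\to\cC_d$ be the right adjoint of inserting $\det$ at $x$.
\end{void}

\begin{lem}
\label{lem-invert}
We have $\int_X\Rep_\zeta(\GL_n)\simeq\bigoplus_{d\in\Z}\lim_N\cC_{d+nN}$, with transition functors $\tau$.
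\end{lem}

\begin{proof}
Let $\mathscr R^+\subset\mathscr R$ be the symmetric monoidal categories generated by the nonnegative powers of $\det$, respectively by all its powers. Then $\Rep_\zeta(\GL_n)=\cA\otimes_{\mathscr R^+}\mathscr R$ as $\mathbb E_X$-algebras.

Factorization homology commutes with relative tensor products. On a commutative algebra, it is the colimit of the constant diagram of commutative algebras indexed by $X$ (\emph{cf.}~\cite[\S1.1]{CZ}). Since $X$ is connected, $\int_X\mathscr R$ is obtained from $\int_X\mathscr R^+$ by inverting the single object $\det_x$. Therefore
$$
\textstyle\int_X\Rep_\zeta(\GL_n)\simeq(\int_X\cA)\otimes_{\mathscr R^+}\mathscr R,
$$
where $\mathscr R^+$ acts at $x$. As an $\mathscr R^+$-module, $\mathscr R$ is the colimit of $\mathscr R^+\to\mathscr R^+\to\cdots$ along $\det$. We conclude by passing to right adjoints.
\end{proof}

\section{Local constructions}
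\label{sec-local}

In this section, we recall Laumon's stacks and realize $\cC_d$ as a category of twisted sheaves on the first of them.

\subsection{Laumon's stacks}

\begin{void}
Fix $d\ge0$. Let $\Coh_k$ be the stack of coherent sheaves $M_k$ on $X$ of rank $k$ and degree $d+k(k-1)(g-1)$. Let $\cE_k$ classify pairs $(M_k,s_k:\omega^{k-1}\to M_k)$, and let $\cY_k\subset\cE_k$ be the open substack where $s_k$ is injective.

Setting $M_k:=M_{k+1}/\omega^k$, we see that $\cE_k$ and $\cY_{k+1}$ are the total spaces of the mutually dual complexes $\RHom(\omega^{k-1},M_k)$ and $\RHom(M_k,\omega^k)[1]$ over $\Coh_k$. In particular, each $\cY_k$ is smooth.

For $k\le n$, we twist $\Coh_k$ by
$$
\cL:=\det\RHom(M,M),\qquad M:=M_k\oplus\omega^k\oplus\cdots\oplus\omega^{n-1}.
$$
For $k<n$, its pullbacks to $\cY_{k+1}$ from $\Coh_k$ and $\Coh_{k+1}$ agree. If $M=M'\oplus M''$, then by Riemann--Roch, scaling $M''$ acts on $\cL$ with weight
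\begin{equation}
\label{eq-weight}
2(\rk M'\deg M''-\rk M''\deg M').
\end{equation}

Twisted sheaves on $\cE_k$ and $\cY_{k+1}$ are monodromic, since dilations are induced by automorphisms of $M_k$. Alternating Fourier transforms with restrictions to $\cY_k\subset\cE_k$, we obtain a $t$-exact functor
$$
\Wh:\Shv_\zeta(\cY_n)\to\Shv_\zeta(\cY_1).
$$
\end{void}

\begin{void}[Covectors]
A covector on $\Coh_k$ is a Higgs field $M_k\to M_k\otimes\omega$. A covector on $\cE_k$ is a map $\theta_k:M_k\to C\otimes\omega$, where $p:M_k\to C$ is the cone of $s_k$. On $\cY_k$, we have $C=M_{k-1}$. The pullback of a Higgs field is its composite with $p$.

The map $\theta_k$ amounts to a class $\varepsilon\in\Ext^1(M_k,\omega^k)$ with a null-homotopy of $s_k\circ\varepsilon$. A covector $\theta_{k+1}$ on $\cY_{k+1}$ amounts to the same data, with $s_k=\theta_{k+1}s_{k+1}$. Moreover, $s_k\circ\varepsilon$ is the Atiyah class of $\RHom(\omega^{k-1},M_k)$ evaluated on $(s_k,\varepsilon)$. So this bijection is the Legendre identification, up to signs which preserve the singular support of monodromic sheaves (\emph{cf.}~\cite{Lau1}). Explicitly, it is given by the Cartesian square
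\begin{equation}
\label{eq-square}
\begin{array}{ccc}
M_{k+1}&\xrightarrow{\ \theta_{k+1}\ }&M_k\otimes\omega\\
\downarrow{\scriptstyle p}&&\downarrow{\scriptstyle p}\\
M_k&\xrightarrow{\ \ \theta_k\ \ }&C\otimes\omega
\end{array}
\end{equation}

We obtain open embeddings $T^*\cY_1\subset T^*\cY_2\subset\cdots$. Covectors in $T^*\cY_1$ are called \emph{cyclic}. By \S\ref{void-fourier}(4), we have
\begin{equation}
\label{eq-ss}
\SSu(\Wh(G))=\SSu(G)\cap T^*\cY_1.
\end{equation}

Given $\xi\in T^*\cY_n$, lift $\theta_n$ to a Higgs field at the generic point of $X$. The iterates of $s_n$ span a subspace which is independent of the lift. Write $M_\xi\subset M_n$ for the corresponding saturated subsheaf and $r(\xi)$ for its rank. Then $\xi\in T^*\cY_k$ if and only if $r(\xi)>n-k$.

For $m\ge1$, let $\Lambda_m\subset T^*\cY_1$ consist of the covectors whose image in $T^*\cY_m$ is the pullback of a nilpotent Higgs field.
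\end{void}

\begin{void}[Coordinates]
For $U\subset X$ open, let $\cY_1(U)\subset\cY_1$ be the locus where $M_0$ is supported in $U$. It takes disjoint unions to products, summed over degrees. The locus where $M_1$ is locally free is the symmetric power $U^{(d)}\supset\Conf_d(U)$.

Suppose that $U$ has a coordinate $z$, and let $V$ be a vector space of dimension $d$. Then $\cY_1(U)$ is the open substack of
$$
\cY_1(\C)=(\gl(V)\times V^*)/\GL(V)
$$
of pairs $(A,w)$ where $A$ has eigenvalues in $U$. Here $V=H^0(M_0)$, with $z$ acting by $A$. A covector is a pair $(B,v)\in\gl(V)\times V$ with $[A,B]=v\otimes w$.

By induction using \eqref{eq-square}, $M_k$ is generated by $V$ and $s_1,\dots,s_k$, subject to
\begin{equation}
\label{eq-relations}
zu=Au+\sum_{i=1}^kw(B^{i-1}u)s_i\qquad(u\in V).
\end{equation}
The map $p$ kills $s_k$, and $\theta_k$ is given by $u\mapsto Bu$, $s_1\mapsto v$, and $s_i\mapsto s_{i-1}$ for $i>1$.

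The form $w$ vanishes on the subspace $V'$ generated by $v$ under $A$ and $B$ (\emph{cf.}~\cite[Lemma 2.9]{Nak}). Thus $v$ is torsion in $M_k$. Also, $A$ and $B$ commute on $V'$ and on $V/V'$, so $\tr(AB)=0$ whenever $B$ is nilpotent.
\end{void}

\begin{lem}
\label{lem-lambda}
In these coordinates, $\Lambda_m$ is the locus where $B$ is nilpotent and $wB^m=0$.
\end{lem}

\begin{proof}
A lift of $\theta_m$ is obtained by adding $a(u)s_m$ and $b_is_m$ to the above images of $u$ and $s_i$, for functions $a(u),b_i$ on $U$. By \eqref{eq-relations}, they must satisfy
$$
w(B^mu)+a((z-A)u)=\sum_ib_i\,w(B^{i-1}u).
$$
Modulo torsion, the lift is a companion matrix with coefficients $b_i$. If it is nilpotent, then $b_i=0$, and $a=-wB^m(z-A)^{-1}$ has no poles. This forces $wB^m=0$ and $a=0$, and then $B$ is nilpotent. Conversely, under these two conditions, $a=b_i=0$ defines a nilpotent lift. As this lift is unique, local lifts glue.
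\end{proof}

\begin{void}[The twisting]
\label{void-twisting}
By Serre duality, on $\cY_1$ we have, up to a constant line,
$$
\cL\simeq\det\RHom(M_0,M_0)\otimes\bigotimes_{i=0}^{n-1}\det H^0(M_0\otimes\omega^{-i})\otimes\det H^0(M_0\otimes\omega^{1-i}).
$$
This line bundle factorizes over disjoint supports. In a coordinate, it is $(\det V)^{2n}$.

At a divisor $D\in X^{(d)}$, we have $M_0=\cO_D(D)$. For a single point, the formula gives $(TX)^{n^2-1}$. So on $\Conf_d(X)$, we recover the twisting of \S\ref{void-hecke}.

Near the diagonal of $X^{(2)}$, generators of $\det H^0(\cO_D)$ and $\det H^0(\cO_D(D))$ are the factorized ones multiplied by $z_1-z_2$ and $(z_1-z_2)^{-1}$, respectively. Hence the factorized generator of $\cL$ is $(z_1-z_2)^{2n-2}$ times a nowhere vanishing one. It follows that half twists act by $\zeta^{n-1}$ on any twisted local system which extends to $U^{(d)}$.
\end{void}

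\subsection{The local category}

\begin{void}
Put $\kappa:=\zeta^{2n}$. For a partition $\nu$ of $d$, write $c(\nu)$ for the sum of the contents $j-i$ of its boxes $(i,j)$. Its maximum is attained only at $(d)$, and its minimum only at $(1^d)$.
\end{void}

\begin{lem}
\label{lem-orbits}
The group $\GL(V)$ has finitely many orbits on pairs $(B,w)$ with $B$ nilpotent. Those which are not irrelevant are indexed by partitions $\nu$ of $d$. On the orbit $O_\nu$:
\begin{enumerate}
\item stabilizers are unipotent;
\item the forms $wB^i$ span a space of dimension $\nu_1$;
\item twisted sheaves have monodromy $\kappa^{c(\nu)}$ along the dilation of $B$.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite[Proposition 2.3]{AH} (see also \cite{Tra}), orbits correspond to pairs of weakly decreasing sequences $a_i,b_i\ge0$, as follows. The space $V^*$ is a sum of Jordan blocks of sizes $a_i+b_i>0$. The vector $w$ is $\sum w_i$, where $w_i$ lies in the $i$th block and has order $a_i$ under $B$.

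Suppose that some $a_i$ vanishes, or that two consecutive $a_i$ or $b_i$ coincide. After a change of basis, one of the $w_i$ is then zero. Scaling that block shows that the orbit is irrelevant.

Otherwise, the blocks have distinct sizes. An automorphism of $(V^*,B)$ then has a diagonal scalar $t_i$ on each block, and is unipotent if all $t_i=1$. For $j\ne i$, the $i$th component of the image of $w_j$ has order less than $a_i$. Thus fixing $w$ forces $t_i=1$.

Let $\nu$ have Frobenius coordinates $(a_i-1\mid b_i)$. Then (2) is clear. The cocharacter with weights $-b_i,\dots,a_i-1$ on the $i$th block fixes $w$ and dilates $B$. Its weights add up to $c(\nu)$, which proves (3).
\end{proof}

\begin{void}
By Lemmas \ref{lem-lambda} and \ref{lem-orbits}, the Legendre transform of $\Lambda_m$ in $A$ is a finite union of conormal bundles. So $\Lambda_m$ is a closed conic Lagrangian.

Let $\cF^m_d(U)\subset\Shv_\zeta(\cY_1(U))$ be the subcategory of sheaves with singular support in $\Lambda_m$. It is independent of $m$ for $m\ge d$, in which case we write $m=\infty$.
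\end{void}

\begin{prop}
\label{prop-local}
For $U\in\Disk(X)$, restriction to $\Conf_d(U)$ identifies the heart of $\cF^n_d(U)$ with $\Hk_d(U)$. Moreover, $\cF^n_d(U)$ is the derived category of its heart.
\end{prop}

\begin{proof}
\emph{Step 1: simple objects.} Identify each component of $U$ with the unit disk or with $\C$. Since $\tr(AB)=0$ on $\Lambda_\infty$, our sheaves are locally constant along the dilation of $A$ in each factor. They thus extend uniquely from disks to $\C$.

The Fourier transform in $A$ identifies $\cF^m_d(\C)$ with the category of twisted sheaves on pairs $(B,w)$ supported where $B$ is nilpotent and $wB^m=0$. So $\cF_d^\infty(\C)$ has one simple object $S_\nu$ for each $\nu$, whose transform is the intermediate extension from $O_\nu$. It lies in $\cF^m_d(\C)$ if and only if $\nu_1\le m$. Its monodromy along the dilation of $A$ is $\kappa^{-c(\nu)}$.

For general $U$, the simple objects are external products of these. Every object is a finite extension of objects $S\otimes W$, with $S$ simple and $W\in\Vect$.

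\emph{Step 2: no simple object vanishes on $\Conf_d$.} This is clear for $d\le1$. By induction, we need only exclude a simple object $S\in\cF_d^\infty(\C)$, $d\ge2$, on whose support $A$ has a single eigenvalue.

Since $\tr B=0$ on $\Lambda_\infty$, the sheaf $S$ is invariant under translation. So its support has an open subset $\C\times O_\nu$. At $(A,w)\in O_\nu$, the conormal space consists of all $(B,v)$ with $[A,B]=v\otimes w$ and $\tr B=0$. All these $B$ must be nilpotent.

Hence $A$ is a single Jordan block, as it would otherwise commute with a nonscalar projector. Moreover, $w$ is cyclic. Indeed, there would otherwise be a basis with $Au_i=u_{i-1}$ and $w=u_j^*$ for some $j\ge2$. The projector $B$ onto the span of $u_j,\dots,u_d$ would then satisfy $[A,B]=u_{j-1}\otimes w$.

Thus $\nu=(d)$, and $S$ has monodromy $\kappa^{c((d))}$. On the other hand, $\SSu(S)$ contains the covector $B=A$, $v=0$. So $S=S_{(d)}$, whose monodromy is $\kappa^{-c((d))}$. This is a contradiction.

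\emph{Step 3: two explicit objects.} The category $\cF^1_d(\C)$ has a single simple object $S^\triv:=S_{(1^d)}$. The locus $\C^{(d)}$ is defined by the nonvanishing of $f:=w\wedge wA\wedge\cdots\wedge wA^{d-1}$, and $\Lambda_1$ is the zero section over it. By Step 2, $S^\triv$ is there a shift of $\K(f^{2n})$. Half twists act on it by $\zeta^{n-1}$ (\emph{cf.}~\S\ref{void-twisting}).

The sheaf $S^\triv$ vanishes at all other points. For $A$ nilpotent, this follows by comparing monodromies. The general case follows by restricting to disks around the eigenvalues.

Exchanging $V$ and $V^*$, we get a simple sheaf on $\gl(V)\times V$: a shift of the extension by zero of $\K(f'^{-2n})$, where $f':=v\wedge Av\wedge\cdots\wedge A^{d-1}v$. Its Fourier transform in $v$ is a simple object of $\cF^\infty_d(\C)$ with monodromy $\kappa^{-c((d))}$. It is therefore $S^\sgn:=S_{(d)}$.

Suppose that $A$ has distinct eigenvalues, with Vandermonde determinant $\Delta$. In an eigenbasis, $f'=\Delta v_1\cdots v_d$ and $f=\Delta w_1\cdots w_d$. The transform in each variable involves an odd shift, so permutations contribute their sign. Thus, on $\Conf_d$,
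$$
S^\sgn\simeq S^\triv\otimes\K(\Delta^{-4n})\otimes\sgn,
$$
and half twists act on $S^\sgn$ by $-\zeta^{-n-1}$.

If $A$ is a nilpotent Jordan block, then $f'$ is the $d$th power of a linear form $w$ with $wA=0$. Using \S\ref{void-fourier}(5) and comparing monodromies, we find:
\begin{equation}
\label{eq-stalk}
\text{on $O_{(1^d)}$, the sheaf $S^\sgn$ has rank one and all other $S_\nu$ vanish.}
\end{equation}

\emph{Step 4: the heart.} By Step 2, every perverse object of $\cF^\infty_d(U)$ is the intermediate extension of its restriction to $\Conf_d(U)$. So restriction is fully faithful on the heart and preserves simple objects.

For $d=2$, the simple objects $S^\triv$ and $S^\sgn$ have different monodromies, so there are no extensions between them and \eqref{eq-hecke} holds. By restriction to small disks, it holds for all $d$.

The heart of $\cF_d^\infty(\C)$ thus embeds in the modules over the Hecke algebra. This algebra is semisimple, with one simple module for each partition of $d$. So the embedding is an equivalence.

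In degree $n+1$, the object $S^\sgn$ is not in $\cF^n_{n+1}(\C)$. Hence the heart of $\cF^n_d(\C)$ maps into $\Hk_d(\C)$. Both have as many simple objects as there are partitions of $d$ with at most $n$ rows, so they coincide. The same holds for products.

\emph{Step 5: higher extensions.} By the K\"unneth formula, it remains to show that $\Ext^i(S_\nu,S_{\nu'})=0$ for $i>0$. We adapt an argument of \cite{GG}.

Under the Riemann--Hilbert correspondence, the Fourier transforms of $S_\nu$ and $S_{\nu'}$ become twisted $\GL(V)$-equivariant D-modules $N$ and $N'$ on the space of pairs $(B,w)$. The twisting parameter can be changed by any integer.

The module corresponding to $S_\nu$ itself has the same global sections as $N$ (\emph{cf.}~\cite{Bry}). By Step 2, it is nonzero on the affine open set $f\ne0$, where $\GL(V)$ acts freely. Clearing denominators gives a nonzero semi-invariant section of $N$. We choose the twisting parameter so that this section is invariant.

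Let $p_1,\dots,p_d$ be the coefficients of the characteristic polynomial of $B$. Let $N_k$ be the quotient of the ring of differential operators by the left ideal generated by the twisted action of $\gl(V)$ and by $p_1^k,\dots,p_d^k$. The symbols of these $d^2+d$ generators cut out a Lagrangian, so they form a regular sequence. Therefore $\RHom(N_k,N')$, in the equivariant derived category, is the Koszul complex of the $p_i^k$ acting on the invariant sections of $N'$. The $p_i$ act locally nilpotently, so $\varinjlim_k\Ext^i(N_k,N')=0$ for $i>0$.

The modules $N_k$ are supported where $B$ is nilpotent, so they lie in the semisimple category of Step 4. Hence the surjections $N_{k+1}\to N_k$ split, and each $\Ext^i(N_k,N')$ vanishes. Finally, the invariant section makes $N$ a quotient, hence a summand, of some $N_k$.
\end{proof}

\subsection{Comparison with factorization homology}

\begin{cor}
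\label{cor-local}
There is a $t$-exact equivalence between $\cF_d:=\cF^n_d(X)$ and $\cC_d$. Both are also the limit over those $U\in\Disk(X)$ which contain $x$.
\end{cor}

\begin{proof}
For a finite subset of $X$, the elements of $\Disk(X)$ containing it form a cofiltered poset. The same is true if we also require $x\in U$. By descent over the manifold $X^{(d)}$, the category $\cF_d$ is thus the limit of the $\cF_d^n(U)$ over either poset.

A diagram of derived categories of semisimple abelian categories and $t$-exact continuous functors is determined by its diagram of hearts. So Proposition \ref{prop-local} identifies this diagram with the one defining $\cC_d$.
\end{proof}

\begin{void}
\label{void-tau}
We identify $\cF_d$ with $\cC_d$ from now on. The functor $\tau$ is the limit of $t$-exact functors $\tau_U:\cF^n_{d+n}(U)\to\cF^n_d(U)$, for $U\ni x$. On $\Conf_d(U\setminus x)$, the functor $\tau_U$ places $n$ additional points near $x$ and takes their sign-isotypic part.
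\end{void}

\section{Global constructions}
\label{sec-global}

In this section, we construct functors from the automorphic category to the categories $\cF_d$, and prove that they induce an equivalence in the limit.

\subsection{Sheaves on $\Coh_n$}

\begin{void}
Let $\cU\subset\Coh_n$ be the quasi-compact open substack of vector bundles whose consecutive Harder--Narasimhan slopes differ by at most $2g$.

Any $M\notin\cU$ is a sum $M'\oplus M''$ with
\begin{equation}
\label{eq-gap}
\Hom(M'',M')=\Hom(M'',M'\otimes\omega)=0.
\end{equation}
Namely, we take $M''$ to be the torsion of $M$ if it is nonzero, and otherwise the part above a large gap in the slopes. The weight \eqref{eq-weight} is nonzero, so $M$ is irrelevant. Twisted sheaves on $\cU$, on $\Coh_n$, and on the corresponding component of $\Bun_n$ are therefore the same.
\end{void}

\begin{lem}
\label{lem-flip}
Let $F$ be a twisted perverse sheaf on $\Coh_n$.
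\begin{enumerate}
\item A Higgs field in $\SSu(F)$ is nilpotent if it is generically nilpotent.
\item If $\SSu(F)$ is nilpotent over $\cU$, then it is nilpotent everywhere.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\phi\in\SSu(F)$ lie over $M=M'\oplus M''$ as above. By \eqref{eq-gap}, $\phi$ is triangular, with diagonal entries $\phi'$ and $\phi''$.

Near the pair $(M',M'')$, extensions $0\to M'\to\widetilde M\to M''\to0$ form a vector bundle over the stack of pairs. It is smooth over $\Coh_n$, because $\Ext^1(M',M'')=0$. The pullback of $F$ is monodromic and vanishes on the zero section.

Lemma \ref{lem-conic} gives a nonsplit $\widetilde M$ and a Higgs field $\tilde\phi\in\SSu(F)$ on it which preserves $M'$ and induces $\phi'$ and $\phi''$. Thus $\tilde\phi$ is nilpotent, or generically nilpotent, exactly when $\phi$ is. Since $\dim\End\widetilde M<\dim\End M$, repeating this step leads to a point of $\cU$. There the two notions agree, and both assertions follow.
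\end{proof}

\begin{void}
Let $\cD_d$ be the category of twisted sheaves with nilpotent singular support on the component of $\Bun_n$ of degree $d+n(n-1)(g-1)$. Here $d$ may be any integer. The nilpotent cone is Lagrangian \cite{Lau2}, so these sheaves are weakly constructible. By Lemma \ref{lem-flip}, we may regard them as sheaves on $\Coh_n$ with nilpotent singular support.

The map $\iota:M\mapsto M(x)$ preserves $\cL$ and $\cU$. It induces equivalences $\iota^*:\cD_{d+n}\simeq\cD_d$.

Write $\mu$ for the slope of $M_n$. We take $d$ large; in particular, $\mu$ exceeds the degrees of $\cO,\omega,\dots,\omega^n$.

For $k<n$, let $\cZ_k\subset\Coh_k$ be the closed substack where $M_k$ has a nonzero locally free quotient of slope at most $\mu$. Its complement is quasi-compact. If $M_k\in\cZ_k$ and $k+1<n$, then $M_{k+1}\in\cZ_{k+1}$.

Scaling the locally free part of $M_k$ and using \eqref{eq-weight}, we see that:
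\begin{equation}
\label{eq-boundary}
\text{points of $\cE_k\setminus\cY_k$ with $M_k\notin\cZ_k$ are irrelevant.}
\end{equation}
\end{void}

\begin{lem}
\label{lem-codim}
Let $\cU_0\subset\Coh_n$ be a quasi-compact open substack. There is a constant $c$ such that the following holds for $N\gg0$ and $M\in\iota^N(\cU_0)$. We have $H^1(M\otimes\omega^{1-n})=0$. The maps $s:\omega^{n-1}\to M$ which are not injective, or have cokernel in $\cZ_{n-1}$, lie in a subvariety of codimension at least $N-c$.
\end{lem}

\begin{proof}
Each such $s$ is killed by a nonzero locally free quotient of $M$ whose slope is at most that of $M$. This condition on quotients is invariant under $\iota$. By Grothendieck's boundedness lemma, these quotients form a family of dimension bounded independently of $N$. Up to a constant, each of them imposes $N$ conditions on $s$, because the sections of $M\otimes\omega^{1-n}$ separate that many points.
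\end{proof}

\subsection{The functor $\Psi$}

\begin{void}
Let $\pi:\cY_n\to\Coh_n$ be the projection and $e$ its relative dimension. It is smooth over $\cU$ for $d\gg0$, but it is not smooth everywhere. Define
$$
\Psi:\cD_d\to\Shv_\zeta(\cY_1),\qquad\Psi(F):=\Wh(\pi^*F[e]).
$$

For a Higgs field $\phi$, write $r(\phi)$ for the degree of its minimal polynomial at the generic point of $X$. We call $\phi$ \emph{regular} if $r(\phi)=n$. In the next lemma, we apply \S\ref{void-approx} to the base change of $\pi$ to a smooth chart of $\Coh_n$.
\end{void}

\begin{lem}
\label{lem-approx}
Suppose that Higgs fields $\phi_j$ approximate a covector $\xi$ at $(M,s)\in\cY_n$.
\begin{enumerate}
\item We have $r(\phi_j)\ge r(\xi)$ for $j\gg0$.
\item If the $\phi_j$ are nilpotent and $\Hom(M/M_\xi,\omega^n)=0$, then the $\phi_j$ are bounded.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P\in X$ be a general point. Locally on the chart, trivialize the fiber at $P$ of the universal sheaf. Let $s_j\to s(P)\neq0$ be the values at $P$ of the sections given by the points $y_j$ of \S\ref{void-approx}.

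For a matrix $m$, the linear function $\phi\mapsto\tr(m\phi(P))$ is represented by a vector field on the chart, linear in $m$. Suppose that $m$ varies with the point of $\cY_n$ and kills the value of the section at $P$. Then this vector field lifts along $\pi$, to one representing $\theta_n\mapsto\tr(m\theta_n(P))$.

Pair the lift with ${}^t\pi'(y_j)\phi_j$. The result differs from $\tr(m(y_j)\phi_j(P))$ by $O(|b_j-\pi(y_j)|\,|\phi_j|)$, which tends to zero. Hence $\phi_j(P)$ converges to $\theta_n(P)$ modulo $s_j$. In other words,
$$
\phi_j(P)=\psi_j+s_j\otimes a_j,
$$
where the $a_j$ are linear forms and $\psi_j$ converges to a lift $\psi$ of $\theta_n(P)$. The iterates of $s_j$ under $\phi_j(P)$ and under $\psi_j$ span the same space. This proves (1).

For (2), suppose that $|\phi_j|\to\infty$ along a subsequence. We may assume that $\phi_j/|\phi_j|$ converges. Its limit is killed by ${}^t\pi'$, so it equals $s\circ a$ for a nonzero map $a:M\to\omega^n$. Nilpotence gives an identity of polynomials in $t$:
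$$
t^n=\det(t-\psi_j)-a_j\bigl(\mathrm{adj}(t-\psi_j)s_j\bigr).
$$
Dividing by $|\phi_j|$ and passing to the limit, we find that $a(P)$ kills $\mathrm{adj}(t-\psi)s(P)$. It therefore kills all iterates of $s(P)$ under $\psi$. As $P$ is general, $a$ factors through $M/M_\xi$. This contradicts the hypothesis.
\end{proof}

\begin{prop}
\label{prop-psi}
For $d\gg0$, the functor $\Psi$ is $t$-exact and takes values in $\cF_d$. The natural map $\Psi(F)\to\Wh(\pi^!F[-e])$ is an isomorphism.
\end{prop}

\begin{proof}
For a cyclic covector, $M/M_\xi=0$, so Lemma \ref{lem-approx}(2) applies. By \S\ref{void-approx} and \eqref{eq-ss}, we have $\SSu(\Psi(F))\subset\Lambda_n$, and the stated map is an isomorphism.

Let $F$ be perverse. Then $\pi^*F[e]$ and $\pi^!F[-e]$ are the $!$-extension and the $*$-extension of a perverse sheaf on $\pi^{-1}(\cU)$. They lie in perverse degrees $\le0$ and $\ge0$, respectively. Since $\Wh$ is $t$-exact, $\Psi(F)$ is perverse.
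\end{proof}

\begin{prop}
\label{prop-ext}
There is a constant $c$ such that, for $d\gg0$ and perverse $F,F'\in\cD_d$, the map $\Ext^i(F,F')\to\Ext^i(\Psi(F),\Psi(F'))$ is bijective for $i\le d/n-c$.
\end{prop}

\begin{proof}
Put $G:=\pi^*F[e]$ and $G':=\pi^!F'[-e]$. Morphisms from $G$ to $G'$ are computed on $\pi^{-1}(\cU)$, the complement of the zero section in a vector bundle of rank $e$. So $\Ext^i(F,F')=\Ext^i(G,G')$ for $i\le2e-2$.

Let $G_k$ and $G'_k$ be the successive transforms on $\cE_k$. By Lemma \ref{lem-codim}, the preimage of $\cZ_{n-1}$ has codimension at least $l:=d/n-c'$ in the fibers of $\pi$ over $\cU$, for a constant $c'$. Hence the $*$-restriction of $G$ to this preimage lies in perverse degrees $\le-l$, and the $!$-restriction of $G'$ lies in degrees $\ge l$. These bounds hold outside $\pi^{-1}(\cU)$ as well, because $G$ is a $!$-extension and $G'$ is a $*$-extension.

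The bounds are preserved by $\Four$, by open restriction, and by restriction of the same kind to a closed substack. By descending induction on $k$, they hold for $G_k$ and $G'_k$ over $\cZ_k$.

By \eqref{eq-boundary}, the fiber of the restriction map
$$
\RHom_{\cE_k}(G_k,G'_k)\to\RHom_{\cY_k}(G_k,G'_k)
$$
is $\RHom(i^*G_k,i^!G'_k)$, where $i$ is the inclusion of a closed substack lying over $\cZ_k$. This fiber lies in degrees $\ge2l$. Composing these maps for $k=n-1,\dots,1$ proves the claim.
\end{proof}

\subsection{Compatibility with the determinant}

\begin{void}
A superscript $+$ will refer to degree $d+n$. We shall transport the functor $\iota^*$ along the chain of Fourier transforms.

For $1\le k\le n$, consider points $(M_k,s_k)\in\cE_k$ and $(M_k^+,s_k^+)\in\cE_k^+$, together with a surjection $M^+_k\to M_k(x)$ taking $s_k^+$ to $s_k$. Its kernel $J$ has length $n-k$. Pull this extension back to $\omega^{k-1}(x)$ and divide by the lift $s_k^+$. This gives an extension $J^+$ of $\omega^{k-1}(x)/\omega^{k-1}$ by $J$.

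Let $\cH_k$ be the stack of such data for which $J^+$ is isomorphic to $\cO/\mathfrak m_x^{n-k+1}$, locally on the test scheme. The graded pieces of $J$ are then identified with $\omega^i(x)/\omega^i$, for $k\le i<n$. This identifies the two pullbacks of $\cL$ to $\cH_k$.

Taking $*$-pullback followed by $!$-pushforward, we obtain
$$
\mathsf H_k:\Shv_\zeta(\cE_k^+)\to\Shv_\zeta(\cE_k).
$$
Since $s_k$ is injective exactly when $s_k^+$ is, $\mathsf H_k$ commutes with restriction to $\cY_k^+$ and $\cY_k$. Note that $\mathsf H_n\pi^*=\pi^*\iota^*$.
\end{void}

\begin{lem}
\label{lem-hecke-fourier}
For $k<n$, we have $\Four\circ\mathsf H_{k+1}\simeq\mathsf H_k\circ\Four$ on $\Shv_\zeta(\cY_{k+1}^+)$, up to a shift.
\end{lem}

\begin{proof}
We work over the stack of sequences $0\to J\to M_k^+\to M_k(x)\to0$ with $J\simeq\cO/\mathfrak m_x^{n-k}$. Over it, consider the commutative square
$$
\begin{array}{ccc}
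E_0:=\RHom(\omega^{k-1}(x),M_k^+)&\to&E^+:=\RHom(\omega^{k-1},M_k^+)\\
\downarrow&&\downarrow\\
E:=\RHom(\omega^{k-1}(x),M_k(x))&\to&E_1:=\RHom(\omega^{k-1},M_k(x))
\end{array}
$$
Put $R:=E^+\times_{E_1}E$ and $R':=E^+\sqcup_{E_0}E$. The cone of $E_0\to R$ is
$$
Q:=\RHom(\omega^{k-1}(x)/\omega^{k-1},J)[1].
$$
Since $R'$ is the cone of $E_0\to E^+\oplus E$, we have, up to signs,
\begin{equation}
\label{eq-linear}
R=(E^+\oplus Q)\times_{R'}E.
\end{equation}

The cohomology $\ell:=H^0(Q)$ is a line bundle, isomorphic to $J/\mathfrak m_xJ$. A point of $R$ is a compatible pair $(s_k^+,s_k)$, and its image in $\ell$ is the class of $J^+$. So $\cH_k\subset R$ is the locus where this image is nonzero.

Dually, a point of $R'^\vee$ consists of extensions $M_{k+1}^+$ and $M_{k+1}$ with a compatible map $M_{k+1}^+\to M_{k+1}(x)$. Its image in $H^0(Q^\vee)=\ell^{-1}$ is the induced map $J\to\omega^k(x)/\omega^k$. The locus where this image is nonzero is the part of $\cH_{k+1}$ lying over $\cY_{k+1}$.

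On our base, the two pullbacks of $\cL$ differ by $\ell^{2n(n-k)}$. On both loci, they are identified using the tautological trivialization of $\ell$. Thus $\mathsf H_{k+1}$ pulls back to $R'^\vee$, tensors with a sheaf on $Q^\vee$, and pushes forward. That sheaf is the extension by zero of a rank one local system on $\ell^{-1}\setminus0$, with monodromy $\zeta^{\pm2n(n-k)}\ne1$. The functor $\mathsf H_k$ has the same description in terms of $R$ and $Q$.

By \S\ref{void-fourier}(5), these two sheaves are Fourier transforms of one another. By \S\ref{void-fourier}(2) and (3), the transform of $\mathsf H_{k+1}$ pushes forward from $E^+\oplus Q$ to $R'$, pulls back to $E$, and pushes forward to $\cE_k$. Base change along \eqref{eq-linear} identifies it with $\mathsf H_k$.
\end{proof}

\begin{prop}
\label{prop-det}
For $d\gg0$, we have $\tau\circ\Psi\simeq\Psi\circ\iota^*$ as functors $\cD_{d+n}\to\cF_d$.
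\end{prop}

\begin{proof}
Both sides are $t$-exact, so we may ignore a uniform shift. Lemma \ref{lem-hecke-fourier} gives $\mathsf H_1\Psi\simeq\Psi\iota^*$. It remains to compare $\mathsf H_1$ with $\tau$.

On $\cH_1$ over $\cY_1$, the divisor of $M_0^+$ is that of $M_0$ plus $nx$. So $\mathsf H_1$ defines functors $\Shv_\zeta(\cY_1^+(U))\to\Shv_\zeta(\cY_1(U))$ for all $U\ni x$, compatibly with restriction.

Over $\Conf_d(U\setminus x)$, the fiber of $\cH_1$ is the stack $O_{(1^n)}/\GL_n$ of local data at $x$. This is the classifying stack of a unipotent group. By \eqref{eq-stalk} and \S\ref{void-tau}, the functors $\mathsf H_1$ and $\tau_U$ therefore agree on $\cF^n_{d+n}(U)$ after restriction to $\Conf_d(U\setminus x)$. Here we use that their identifications of the twistings differ by an algebraic unit on $(X\setminus x)^{(d)}$. Such a unit is constant, since the boundary in $X^{(d)}$ is an irreducible divisor.

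For $U\in\Disk(X)$ containing $x$, let $\cF'(U)\subset\cF^n_{d+n}(U)$ consist of the objects which $\mathsf H_1$ sends into $\cF^n_d(U)$. By Proposition \ref{prop-local}, it is generated by a set of simple objects. These subcategories are stable under restriction and contain the restrictions of the objects $\Psi(F)$.

Restriction from $\cF^n_d(U)$ to $\Conf_d(U\setminus x)$ is $t$-exact and conservative. It is fully faithful on the heart, because removing $x$ induces a surjection on braid groups. So $\mathsf H_1$ is $t$-exact on $\cF'(U)$, and our isomorphism extends uniquely to $\mathsf H_1\simeq\tau_U$ on the heart of $\cF'(U)$.

These isomorphisms are compatible with restriction, by uniqueness. All the categories involved are derived categories of semisimple hearts, so we obtain an isomorphism of maps of diagrams. Passing to the limit over $U$ gives $\mathsf H_1\Psi\simeq\tau\Psi$.
\end{proof}

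\subsection{Regular Higgs fields}

\begin{lem}
\label{lem-regular}
For every quasi-compact open $\cU_0\subset\Coh_n$, there is a quasi-compact open $\cU_1\subset\Coh_n$ with the following property.

Let $F$ be a twisted perverse sheaf on $\Coh_n$. Suppose that $\SSu(F)$ contains a non-nilpotent Higgs field $\phi$ over $\cU_0$ with $r(\phi)<n$. Then it contains a non-nilpotent $\phi'$ over $\cU_1$ with $r(\phi')>r(\phi)$.
\end{lem}

\begin{proof}
Applying a power of $\iota$, we may take $d$ large in terms of $\cU_0$. Let $M$ be the sheaf underlying $\phi$.

\emph{Step 1: choice of a section.} By Lemma \ref{lem-flip}, $\phi$ is not generically nilpotent. Choose a point $P$ near which $M$ is locally free, and an eigenvector $\beta$ of ${}^t\phi(P)$ with nonzero eigenvalue. Extend this eigenvalue to a $1$-form $y$ near $P$.

Let $s:\omega^{n-1}\to M$ be a general map with $\beta(s(P))=0$. By Lemma \ref{lem-codim}, $s$ is injective, its cokernel is not in $\cZ_{n-1}$, and $\pi$ is smooth at $(M,s)$. So $\xi:=\pi^*\phi$ belongs to $\SSu(\pi^*F)$.

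Moreover, $r(\xi)=r(\phi)$. Indeed, the sections killed generically by a given proper divisor of the minimal polynomial of $\phi$ form a subspace of codimension at least $2$.

Call a covector \emph{singular} if the cone of $\theta_k-yp$ has nonzero $H^0$ at $P$. By \eqref{eq-square}, this does not depend on $k$. The covector $\xi$ is singular, thanks to $\beta$. The pullback of a nilpotent Higgs field is not.

\emph{Step 2: leaving the boundary.} Put $k:=n-r(\phi)$, and let $G_k$ be the transform of $\pi^*F$ on $\cE_k$. Then $\xi$ is a covector in $\SSu(G_k)$ at a point where $s_k$ lands in the torsion $T\subset M_k$. We have $M_k\notin\cZ_k$, so $\cE_k$ is a vector bundle near this point. Put $L:=M_k/T$.

Let $Y_0$ be the stack of triples $(L,T,\bar s:\omega^{k-1}\to T)$, where $T$ is torsion and $L$ is a vector bundle of rank $k$ all of whose locally free quotients have slope greater than $\mu$. Let $Y$ classify extensions $0\to L\to M_k\to T\to0$ together with a lift $s_k$ of $\bar s$.

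Then $Y\to Y_0$ is a vector bundle with fiber $\Ext^1(C',L)$, where $C'$ is the cone of $\bar s$. The map $Y\to\cE_k$ is smooth. By \eqref{eq-boundary}, $G_k$ vanishes on the zero section.

On the zero section, $M_k=L\oplus T$ and $C=L\oplus C'$. So $\theta_k$ is triangular, with diagonal entries a Higgs field $\psi$ on $L$ and a map $\theta':T\to C'\otimes\omega$. These entries form its restriction to $Y_0$.

Lemma \ref{lem-conic} gives a new covector in $\SSu(G_k)$, at a nonzero point of the same fiber, which preserves $L$ and induces the same $\psi$ and $\theta'$. If $\psi$ is nilpotent, then $\psi-y$ is invertible near $P$. In that case the new covector is again singular.

If the new section still lands in the torsion, then the torsion has become shorter, and we repeat the procedure. The new pair $(L,\psi)$ contains the old one with finite colength. After finitely many steps, we reach a covector
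$$
\tilde\xi\in\SSu(\pi^*F)\cap T^*\cY_k\qquad\text{with }\widetilde M_k\notin\cZ_k,
$$
and an injection $f:L\to\widetilde M_k$ satisfying $\theta_kf=pf\psi$. If $\psi$ is nilpotent, then $\tilde\xi$ is singular.

\emph{Step 3: conclusion.} The sheaves $\widetilde M_n$ which can arise form a bounded family, since $\widetilde M_k\notin\cZ_k$. We choose $\cU_1$ to contain them.

Approximate $\tilde\xi$ by Higgs fields $\phi_j\in\SSu(F)$. For $j\gg0$, they lie over $\cU_1$. By Lemma \ref{lem-approx}(1), they satisfy $r(\phi_j)\ge r(\tilde\xi)>r(\phi)$. It remains to show that they are not all nilpotent.

Suppose that they are. The sheaf $\widetilde M_n/M_{\tilde\xi}$ is a quotient of $\widetilde M_k$, so it has no nonzero map to $\omega^n$. By Lemma \ref{lem-approx}(2), the $\phi_j$ are bounded. Hence $\tilde\xi=\pi^*\tilde\phi$ for a nilpotent Higgs field $\tilde\phi$.

The squares \eqref{eq-square} lift $f$ to an injection $L\to\widetilde M_n$ satisfying $\theta_nf=pf\psi$. Thus $\tilde\phi f-f\psi$ factors through a map $L\to\omega^n$, which is zero. It follows that $\psi$ is nilpotent, so $\tilde\xi$ is singular. This contradicts the nilpotence of $\tilde\phi$.
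\end{proof}

\begin{cor}
\label{cor-regular}
There is a quasi-compact open $\cU'\subset\Coh_n$ containing $\cU$ with the following property. If $F$ is a twisted perverse sheaf on $\Coh_n$, and all regular Higgs fields in $\SSu(F)$ over $\cU'$ are nilpotent, then $\SSu(F)$ is nilpotent.
\end{cor}

\begin{proof}
If $\SSu(F)$ is not nilpotent, then it contains a non-nilpotent Higgs field over $\cU$, by Lemma \ref{lem-flip}. Apply Lemma \ref{lem-regular} at most $n-1$ times.
\end{proof}

\subsection{The Ben-Zvi--Nadler conjecture for $\GL_n$}

\begin{prop}
\label{prop-descent}
Put $N_0:=2ng+1$. For $d\gg0$ and every perverse $G_1\in\cF_d$, there is a perverse $F\in\cD_d$ and a map $G_1\to\Psi(F)$ which becomes an isomorphism after applying $\tau^{N_0}$.
\end{prop}

\begin{proof}
Let $\cV\subset\Coh_n$ be the open substack where every nonzero locally free quotient of $M\otimes\omega^{1-n}$ has slope greater than $2g$. Over $\cV$, the sections of $M\otimes\omega^{1-n}$ form a vector bundle and separate any two points. Hence the sections landing in a given subsheaf of rank less than $n$ have codimension at least $2$. We take $d$ so large that $\cV$ contains the appropriate translate of $\cU'$ under $\iota$.

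Reverse the steps of $\Wh$, using extension by zero, and apply $\pH^0$. This gives a weakly constructible perverse sheaf $G$ on $\cY_n$ with $\Wh(G)=G_1$. By \eqref{eq-ss}, the cyclic covectors in $\SSu(G)$ are pullbacks of nilpotent Higgs fields.

Scalars act trivially on $\cL$. So over $\cV$, the sheaf $G$ descends to an open subset of the projective bundle of sections $\bar\pi:\mathbf P\to\cV$, of relative dimension $l=e-1$. Let $\overline G$ be its intermediate extension to $\mathbf P$, normalized to be perverse. Put
$$
F:=\pH^l\bar\pi_*\overline G,
$$
extended by zero to $\Coh_n$. The natural map $\overline G\to\bar\pi^*F[l]$ is surjective (\emph{cf.}~\cite[\S4.2.6]{BBD}). Its kernel $G'$ satisfies $\pH^l\bar\pi_*G'=0$, because projective space has no odd cohomology.

\emph{Step 1: $F$ belongs to $\cD_d$.} Let $\phi\in\SSu(F)$ be a regular Higgs field over $\cV$. A general section is cyclic for $\phi$. The resulting cyclic covector lies in $\SSu(G)$, so it is the pullback of a nilpotent Higgs field. Since $\pi$ is smooth over $\cV$, that Higgs field is $\phi$. Corollary \ref{cor-regular} now applies.

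\emph{Step 2: $\SSu(G')$ contains no cyclic covector.} Suppose otherwise, and work on a chart of $\cV$. Some irreducible component of $\SSu(G')$ is then generically cyclic. It is Lagrangian and consists of pullbacks. So it is the pullback of an irreducible conic Lagrangian $\Lambda'$, whose general point $(M,\phi)$ is regular nilpotent.

The Higgs fields whose pullback meets $\SSu(G')$ form a closed isotropic set. This set therefore coincides with $\Lambda'$ near $(M,\phi)$. Choose a holomorphic function $h$ near $M$, with $h(M)=0$, such that $dh$ meets $\Lambda'$ transversally at $\phi$. Near $M$, the vanishing cycles of $G'$ along $h\bar\pi$ form a perverse sheaf $W$ supported on the fiber $\mathbf P_M$.

The sections which are cyclic for $\phi$ form the complement in $\mathbf P_M$ of a linear subspace of codimension at least $2$. At each of them, $G'$ is microlocally a pullback along $\bar\pi$ (\emph{cf.}~\cite[Proposition 6.6.2]{KS}). So $W$ is a shifted local system on this open set. It is nonzero, its stalk being the microlocal stalk of $G'$ (\emph{cf.}~\cite[\S7.5]{KS}).

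This open set is simply connected, and its complement contributes only in degrees $\le l-2$. Hence $H^l(\mathbf P_M,W)\ne0$. But vanishing cycles are $t$-exact and commute with proper pushforward. So this group is the space of vanishing cycles of $\pH^l\bar\pi_*G'=0$, a contradiction.

\emph{Step 3: the map.} Since $\pi^!F$ is a $*$-extension from $\pi^{-1}(\cV)$, we obtain a map $G\to\pi^!F[-e]$ on $\cY_n$. Applying $\Wh$ and Proposition \ref{prop-psi} gives $G_1\to\Psi(F)$. Let $K\in\cF_d$ be its kernel or cokernel. By Step 2, no covector in $\SSu(K)$ has $M_n\in\cV$.

Suppose that $\tau^{N_0}K\ne0$. By \S\ref{void-tau}, the restriction of $K$ to a suitable union of disks has a summand which is an external product of $N_0$ copies of $S^\sgn$ in degree $n$ and $d-nN_0$ copies of $S^\triv$ in degree $1$.

The singular support of $S^\sgn$ contains a covector with $A=0$, $v=0$, and $(B,w)\in O_{(n)}$. Combining these, we get a covector in $\SSu(K)$ for which \eqref{eq-relations} gives
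$$
M_n\simeq\cO(D+D')\oplus\omega(D)\oplus\cdots\oplus\omega^{n-1}(D),
$$
with $D$ and $D'$ effective and $\deg D=N_0$. This bundle lies in $\cV$, a contradiction. Since $\tau$ is $t$-exact, the proposition follows.
\end{proof}

\begin{thm}
\label{thm-main}
There is an equivalence of DG categories
$$
\int_X\Rep_\zeta(\GL_n)\simeq\Shv_{\Nilp,\zeta}(\Bun_n).
$$
\end{thm}

\begin{proof}
The right-hand side is $\bigoplus_{d\in\Z}\cD_d$. Fix $d$, and identify all the $\cD_{d+nN}$ with $\cD_d$ using $\iota^*$. By Proposition \ref{prop-det}, the functors $\Psi$ for $N\gg0$ assemble into a $t$-exact functor
\begin{equation}
\label{eq-limit}
\cD_d\to\lim_N\cF_{d+nN}.
\end{equation}
By Lemma \ref{lem-invert} and Corollary \ref{cor-local}, it suffices to prove that \eqref{eq-limit} is an equivalence.

By Proposition \ref{prop-ext}, \eqref{eq-limit} is bijective on all $\Ext$ groups between perverse sheaves.

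Let $(G_N)$ be an object in the heart of the limit. For $N\gg0$, Propositions \ref{prop-descent} and \ref{prop-det} show that $G_N\simeq\tau^{N_0}G_{N+N_0}$ has the form $\Psi(F_N)$, with $F_N\in\cD_d$ perverse. By Proposition \ref{prop-ext}, the isomorphisms $\tau G_{N+1}\simeq G_N$ come from isomorphisms $F_{N+1}\simeq F_N$. Hence $(G_N)$ lies in the essential image.

Thus \eqref{eq-limit} is an equivalence on bounded objects. Both $t$-structures are left and right complete, so it is an equivalence.
\end{proof}

\end{document}
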